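# The Erdős–Rothschild problem for any number of colours and all large cliques

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F(n,r,k)$ be the maximum number of $r$-edge-colourings of an $n$-vertex graph with no monochromatic $K_k$. For $r\ge4$, the exponential growth rate of $F(n,r,k)$ was known for only five pairs $(r,k)$. We determine it for every $r$ and all sufficiently large $k$, and also whenever $k-1\ge r-1$ is a prime power. In these cases the extremal graphs are complete multipartite with $(k-1)^t$ almost equal parts, where $t$ is an explicit integer within $1$ of $(1-e^{-e^{-\gamma}})r$ and $\gamma$ is Euler's constant. This follows from an upper bound that holds for all $r$ and $k$ and is attained exactly when a certain MDS code exists. In all other cases the bound is correct up to an error exponentially small in $r$.

## 1. Introduction

Throughout, $r\ge2$, $k\ge3$ and $q=k-1$. Logarithms are natural, and $\log^+d=\log\max(d,1)$.

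An $r$-edge-colouring is *valid* if it has no monochromatic $K_k$. In 1974 Erdős and Rothschild [7] asked for the maximum number $F(n,r,k)$ of valid colourings of an $n$-vertex graph. Graphs attaining the maximum are *extremal*. Write $T_N(n)$ for the $N$-partite Turán graph, and put
$$Q(r,k)=\lim_{n\to\infty}\frac{\log F(n,r,k)}{n^2/2}.$$
The limit exists by [1].

### Previous results

Yuster [17] solved the case $(r,k)=(2,3)$. Alon, Balogh, Keevash and Sudakov [1] proved that, for large $n$, the graph $T_q(n)$ is extremal when $r\in\{2,3\}$ and is not extremal when $r\ge4$. They also showed that
$$Q(r,k)=\log\big(r(1-1/q)\big)+o(1)\quad\text{as }\max(r,k)\to\infty.$$

For $r\ge4$, the value of $Q(r,k)$ was known for five pairs:

- $(4,3)$ and $(4,4)$, by [1], with exact results by Pikhurko and Yilma [16];
- $(5,3)$ and $(6,3)$, by Botler, Corsten, Dankovics, Frankl, Hàn, Jiménez and Skokan [4];
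- $(7,3)$, by Pikhurko and Staden [14].

Pikhurko, Staden and Yilma [15] expressed $Q(r,k)$ as the value of a finite optimisation problem, and [14] gives a criterion for turning its solution into an exact result. Liu, Sharifzadeh and Staden [12], whose paper was our starting point, asymptotically solved the sum-free analogue for up to five colours and stressed how little is known for graphs. The recent account in [9] lists the five cases above and notes that there is no conjecture for general $(r,k)$.

### New results

For $1\le j\le r$ define
$$\lambda_j=\sum_{i=0}^{j-1}(-1)^{j-1-i}\binom ri\binom{r-i-1}{r-j}\log(r-i).\tag{1}$$
Thus $\lambda_1=\log r$ and $\lambda_2=r\log(r-1)-(r-1)\log r$. We will see that this sequence is strictly decreasing. Let $t=t(r)$ be the number of its positive terms. For $r=2,\dots,9$, the values of $t$ are $1,1,2,2,3,3,4,4$. In general,
$$\lfloor\theta r\rfloor\le t\le\lceil\theta r\rceil,\qquad\theta=1-e^{-e^{-\gamma}}=0.4296\ldots\tag{2}$$
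Put
$$U=U(r,k)=(q-1)\sum_{j=1}^t\lambda_jq^{-j}.$$

An *$(r,t,q)$ MDS code* is a set of $q^t$ words in $[q]^r$ with pairwise Hamming distances at least $r-t+1$. Equivalently, its projection onto any $t$ coordinates is a bijection onto $[q]^t$. Linearity is not required.

**Theorem 1.** *For all $r\ge2$ and $k\ge3$ we have $Q(r,k)\le U(r,k)$. Equality holds if and only if an $(r,t,q)$ MDS code exists.*

**Theorem 2.** *Suppose that an $(r,t,q)$ MDS code exists, and let $N=q^t$. There are constants $C_0,\dots,C_{N-1}>0$ such that*
$$F(n,r,k)=(C_{n\bmod N}+o(1))\,e^{Un^2/2}.$$
*For large $n$, every extremal graph is complete $N$-partite, with parts of size $n/N+O(1)$. If also $N\mid n$, then $T_N(n)$ is the unique extremal graph. Moreover $C_0=N!\,M/(q!)^r$, where $M$ is the number of $(r,t,q)$ MDS codes.*

**Corollary 3.** *We have $Q(r,k)=U(r,k)$, and the conclusions of Theorem 2 hold, in each of the following cases.*

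1. *$r$ is arbitrary and $q\ge r-1$ is a prime power.*
2. *$r$ is arbitrary and $k\ge k_0(r)$.*
3. *$r=4$ and $k\notin\{3,7\}$. Here $Q=(1-\frac1q)(\log4+\frac1q\log\frac{81}{64})$.*
4. *$r=5$ and $k\notin\{3,4,7,11\}$. Here $Q=(1-\frac1q)(\log5+\frac1q\log\frac{1024}{625})$.*

*Proof.* For part 1, use extended Reed–Solomon codes.

For part 2, Keevash [10, Theorem 1.7] shows that, for fixed $r,t$ and large $q$, the complete $r$-partite $t$-uniform hypergraph with parts of size $q$ decomposes into complete $t$-uniform hypergraphs on $r$ vertices. Such a decomposition is an $(r,t,q)$ MDS code.

An $(r,2,q)$ MDS code is equivalent to $r-2$ mutually orthogonal Latin squares of order $q$. Two such squares exist for $q\notin\{2,6\}$, and three exist for $q\notin\{2,3,6,10\}$; see [6]. This gives parts 3 and 4. ∎

The next theorem does not require MDS codes. Write $d_H$ for Hamming distance, and put $B=\mathbb E\log^+X$, where $X\sim\operatorname{Bin}(r,1-1/q)$.

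**Theorem 4.**

(a) *For all $r$ and $k$, we have $B\le Q(r,k)\le U\le B+8q^{-t}/t$.*

(b) *For large $n$, every complete multipartite extremal graph has at least $q^{t-1}/9$ parts.*

(c) *If $r\ge80$ or $k\ge k_0(r)$, and hence for all but finitely many pairs $(r,k)$, then*
$$Q(r,k)=\max_\mu\sum_{x,y\in[q]^r}\mu(x)\mu(y)\log^+d_H(x,y),$$
*where $\mu$ ranges over probability distributions on $[q]^r$.*

Motivated by Hadamard matrices, Pikhurko and Staden [14, §1.2] asked whether, for triangles, certain Turán graphs with at most $r+4$ parts are always extremal. By (2) and part (b), the answer is no for every $r\ge24$.

We do not determine $Q(r,k)$ exactly when the code does not exist. For four colours, this leaves only $k=7$ open. When $N\nmid n$, the precise part sizes in Theorem 2 are reduced to a finite maximisation that depends only on $r$, $k$ and $n\bmod N$.

The main difficulty is that a union of $j$ graphs without $K_{q+1}$ can have density greater than $1-q^{-j}$. For example, $K_5$ is a union of two $5$-cycles. Section 3 shows that the bounds $1-q^{-j}$ nevertheless hold after summation over $j$. Section 4 expands the logarithm so that this is the inequality needed.

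## 2. Templates and quoted results

A *weighting* of a finite set $V$ is a function $\nu:V\to[0,\infty)$. Write $\nu(A)=\sum_{x\in A}\nu(x)$ and $|\nu|=\nu(V)$.

For a graph $G$ on $V$, let $\Gamma(x)$ be the neighbourhood of $x$, and let $\bar\Gamma(x)=V\setminus\Gamma(x)$. Thus every vertex is its own non-neighbour. Put
$$\rho_G(\nu)=\sum_{x\in V}\nu(x)\,\nu(\bar\Gamma(x)).$$
The Motzkin–Straus theorem [13] states that
$$\rho_G(\nu)\ge|\nu|^2/q\quad\text{if $G$ is $K_{q+1}$-free.}\tag{3}$$

A *template* $\mathcal T=(V,\mu,G_1,\dots,G_r)$ consists of a finite set $V$, a positive weighting $\mu$ with $|\mu|=1$, and $K_k$-free graphs $G_1,\dots,G_r$ on $V$. Let $d(x,y)$ be the number of $i$ with $xy\in E(G_i)$, so that $d(x,x)=0$. The *value* of the template is
$$\operatorname{val}(\mathcal T)=\sum_{x,y\in V}\mu(x)\mu(y)\log^+d(x,y).$$
The template is *reduced* if $d(x,y)\ge2$ whenever $x\ne y$. It is a *code template* if $V$ can be identified with a subset of $[q]^r$ so that $G_i$ joins exactly the words that differ in coordinate $i$. In that case $d=d_H$.

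A colouring of a multipartite graph with parts $(X_x)_{x\in V}$ *follows* $\mathcal T$ if colour $i$ appears between $X_x$ and $X_y$ only when $xy\in E(G_i)$. Such colourings are valid. Counting them shows that $\operatorname{val}(\mathcal T)\le Q(r,k)$. We call $\mathcal T$ *optimal* if equality holds.

**Theorem A** ([15, Theorems 4 and 5, Lemma 6]). *An optimal reduced template exists. If $n$ is large and some extremal graph is complete multipartite with $N$ parts, then there is an optimal template with at most $N$ vertices.*

The pair $(r,k)$ has the *strong extension property* if the following holds for every optimal reduced template. Suppose that a new vertex $w$ is added to the graphs $G_i$, keeping them $K_k$-free, and that
$$\sum_{y\in V}\mu(y)\log^+d(w,y)=Q(r,k).$$
Then some $x\in V$ has the same neighbourhood as $w$ in every $G_i$.

**Theorem B** ([14, Theorem 1.6]). *Suppose that $(r,k)$ has the strong extension property. For large $n$, every extremal graph is complete multipartite, say with parts $X_1,\dots,X_N$. All but an $o(1)$ proportion of its valid colourings follow some optimal reduced template on $[N]$, which may depend on the colouring.*

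## 3. A Turán theorem for successive unions

The first lemma is a weighted form of Fajtlowicz's bound $\alpha\ge2n/(\Delta+\omega+1)$ [8]. Its proof combines his exchange argument with the Motzkin–Straus method. Local versions of his bound are studied by Kelly and Postle [11], and we believe a similar quadratic inequality appears in work of Abiad, Kumar and Pragada on such versions. We claim no priority for this lemma.

**Lemma 5.** *Let $G$ be $K_{q+1}$-free. Suppose that $a:V\to(0,\infty)$ satisfies $a(I)\le1$ for every independent set $I$. Then every weighting $z$ satisfies*
$$\Phi(z):=\rho_G(z)+\sum_x\frac{z(x)^2}{a(x)}\ge\frac2q|z|^2.$$

*Proof.* By homogeneity, it suffices to consider a minimiser $z$ of $\Phi$ subject to $|z|=1$. Delete the vertices of weight zero and put $h(x)=z(x)/a(x)$. The Lagrange condition gives
$$z(\bar\Gamma(x))+h(x)=\Phi(z)\quad\text{for every }x.$$

Among the cliques of maximum size, choose $K$ to maximise $\sum_{v\in K}h(v)$. For $v\in K$, let $I_v$ be the set of vertices whose only non-neighbour in $K$ is $v$. In particular $v\in I_v$.

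The set $I_v$ is independent, since otherwise we could replace $v$ by two adjacent vertices of $I_v$ and enlarge $K$. Each $y\in I_v$ satisfies $h(y)\le h(v)$, since $y$ can replace $v$. Hence
$$z(I_v)=\sum_{y\in I_v}a(y)h(y)\le h(v).$$

Every vertex has a non-neighbour in $K$, and has at least two unless it lies in some $I_v$. Therefore
$$2\le\sum_{v\in K}\big(z(\bar\Gamma(v))+z(I_v)\big)\le|K|\,\Phi(z)\le q\,\Phi(z).\qquad∎$$

The next lemma provides a substitute for a partition into $q$ independent sets.

**Lemma 6.** *Let $G$ be $K_{q+1}$-free and let $\nu$ be a weighting. There are functions $f_I:V\to[0,1]$, indexed by the independent sets $I$, such that $f_I$ vanishes outside $I$, $\sum_If_I(x)^2\le1$ for all $x$, and*
$$\rho_G(\nu)+\sum_I|f_I\nu|^2\ge\frac2q|\nu|^2.$$
*Here $f_I\nu$ is the pointwise product.*

*Proof.* We may assume that $\nu$ is positive, by restricting to its support and extending the functions by zero.

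For a probability distribution $\pi$ on the independent sets, put $p(x)=\sum_{I\ni x}\pi_I$. Choose $\pi$ to maximise
$$R=\sum_x\nu(x)\sqrt{p(x)}.$$
Every $p(x)$ is positive. Otherwise, mixing $\pi$ with weight $\epsilon$ on $\{x\}$ would gain $\nu(x)\sqrt\epsilon$ and lose only $O(\epsilon)$.

Differentiating in the direction of the point mass at $I$ gives
$$\sum_{x\in I}\frac{\nu(x)}{\sqrt{p(x)}}\le R.$$
So Lemma 5 applies with $a(x)=\nu(x)/(R\sqrt{p(x)})$. Since $\sum_x\nu(x)^2/a(x)=R^2$, it gives
$$\rho_G(\nu)+R^2\ge2|\nu|^2/q.$$

Define $f_I(x)=\sqrt{\pi_I/p(x)}$ for $x\in I$. Then $\sum_If_I(x)^2=1$. By Jensen's inequality,
$$\sum_I|f_I\nu|^2=\sum_I\pi_I\Big(\sum_{x\in I}\frac{\nu(x)}{\sqrt{p(x)}}\Big)^2\ge\Big(\sum_x\frac{\nu(x)p(x)}{\sqrt{p(x)}}\Big)^2=R^2.\qquad∎$$

**Theorem 7.** *Let $G_1,\dots,G_s$ be $K_{q+1}$-free graphs on $V$. Let $c_1,\dots,c_s\ge0$, and suppose that*
$$c_j\ge v_j:=\sum_{i=j+1}^sc_iq^{j-i}\qquad(1\le j\le s).$$
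*Then every weighting $\nu$ satisfies*
$$\sum_{j=1}^sc_j\,\rho_{G_1\cup\dots\cup G_j}(\nu)\ge|\nu|^2\sum_{j=1}^sc_jq^{-j}.$$

*Proof.* We use induction on $s$. The case $s=1$ is (3).

Apply Lemma 6 to $G_1$ and $\nu$. The sum $\sum_If_I(x)f_I(y)$ vanishes on the edges of $G_1$, and is at most $1$ everywhere by Cauchy–Schwarz. So every graph $H$ on $V$ satisfies
$$\rho_{G_1\cup H}(\nu)\ge\sum_I\rho_H(f_I\nu).$$
Apply the induction hypothesis to $G_2,\dots,G_s$, with coefficients $c_2,\dots,c_s$, and to each weighting $f_I\nu$. Together with (3) and Lemma 6, this gives
$$\begin{aligned}\sum_jc_j\,\rho_{G_1\cup\dots\cup G_j}(\nu)&\ge c_1\rho_{G_1}(\nu)+v_1\sum_I|f_I\nu|^2\\&=(c_1-v_1)\rho_{G_1}(\nu)+v_1\Big(\rho_{G_1}(\nu)+\sum_I|f_I\nu|^2\Big)\\&\ge\frac{c_1+v_1}{q}\,|\nu|^2.\end{aligned}$$
Finally, $(c_1+v_1)/q=\sum_jc_jq^{-j}$. ∎

Since $q\ge2$, every positive non-increasing sequence satisfies $c_j>v_j$ for all $j$.

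## 4. An expansion of the logarithm

Let $\xi_1,\dots,\xi_r$ be independent exponential random variables of rate $1$, with order statistics $\xi_{(1)}<\dots<\xi_{(r)}$. By inclusion–exclusion,
$$\mathbb P(\xi_{(j)}>u)=\sum_{i=0}^{j-1}(-1)^{j-1-i}\binom ri\binom{r-i-1}{r-j}e^{-(r-i)u}.$$
The coefficients sum to $1$, as one sees by taking $u=0$. An exponential variable of rate $d$ has expected logarithm $-\gamma-\log d$. Thus (1) says that
$$\lambda_j=-\gamma-\mathbb E\log\xi_{(j)}.\tag{4}$$
In particular, $b_j:=\lambda_j-\lambda_{j+1}$ is positive for $1\le j<r$.

**Lemma 8.** *The bounds (2) hold, and $\lambda_{t+1}<0$. Moreover,*
$$\frac1j\le b_j\le\frac1j+\frac1{r-j}\quad(j\le r-1),\qquad\frac{b_{j+1}}{b_j}\le\frac{j(r-j)}{(j+1)(r-j-1)}\quad(j\le r-2).\tag{5}$$

*Proof.* We use the standard formula $\mathbb E\xi_{(j)}=\sum_{i=r-j+1}^r1/i$. If $1\le j\le\theta r$, then
$$\mathbb E\xi_{(j)}<\log\frac r{r-j}\le e^{-\gamma}.$$
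So $\lambda_j>0$ by (4) and Jensen's inequality.

Now suppose that $j-1\ge\theta r$, and put $Y=\log(1-e^{-\xi_{(j)}})$. The decreasing map $u\mapsto-\log(1-e^{-u})$ preserves the exponential distribution. So $-Y$ is distributed as $\xi_{(r-j+1)}$, and
$$\mathbb EY=-\sum_{i=j}^r\frac1i>\log\frac{j-1}r\ge\log\theta.$$
Also $\log\xi_{(j)}=\log\sum_{m\ge1}e^{mY}/m$ is an increasing convex function of $Y$. Hence $\mathbb E\log\xi_{(j)}>\log(-\log(1-\theta))=-\gamma$, and $\lambda_j<0$. This proves (2). In particular,
$$1\le t\le\lceil r/2\rceil\le r-1.$$

By definition $\lambda_{t+1}\le0$. By (1), it is a combination of $\log(r-t),\dots,\log r$ with nonzero integer coefficients. To show that it is nonzero, it suffices to find a prime dividing exactly one of $r-t,\dots,r$.

If $r-t\le t+1$, take a prime in $(r/2,r]$, which exists by Bertrand's postulate. Otherwise use Sylvester's theorem: a product of $t+1$ consecutive integers, each greater than $t+1$, has a prime factor greater than $t+1$.

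It remains to prove (5). By (4),
$$b_j=\int_0^\infty\mathbb P(\xi_{(j)}\le u<\xi_{(j+1)})\frac{du}u=\binom rj\int_0^\infty(1-e^{-u})^je^{-(r-j)u}\frac{du}u.$$
Substitute $(1-e^{-u})/u=\int_0^1e^{-su}\,ds$ and evaluate the resulting beta integral in $u$. This gives
$$jb_j=\int_0^1\prod_{i=1}^j\frac{r-i+1}{r-i+s}\,ds.$$
The $i$th factor lies between $1$ and $(r-i+1)/(r-i)$. All the inequalities in (5) follow. ∎

From now on, put
$$c_j=b_j\quad(1\le j<t),\qquad c_t=\lambda_t,\qquad v_j=\sum_{i=j+1}^tc_iq^{j-i}.$$
For $j<t$ we have $2j+1\le r$, so $b_{j+1}\le b_j$ by (5). Also $0<c_t<b_t$. Hence
$$c_1\ge\dots\ge c_t>0\qquad\text{and}\qquad c_j>v_j\quad(1\le j\le t).\tag{6}$$
Summation by parts gives $U=\log r-\sum_{j=1}^tc_jq^{-j}$.

**Lemma 9.** *For each integer $0\le d\le r$,*
$$\log^+d=\log r-\sum_{j=1}^tc_j\frac{\binom{r-d}j}{\binom rj}-\varepsilon(d),\tag{7}$$
*where $\varepsilon(d)>0$ if $1\le d\le r-t$, and $\varepsilon(d)=0$ otherwise.*

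*Proof.* For $d=0$, use $\sum_jc_j=\lambda_1=\log r$.

For $d\ge1$, let $J$ be the rank of $\min(\xi_1,\dots,\xi_d)$ among all $r$ variables. This minimum is exponential of rate $d$, and $J$ is independent of the order statistics. So $\mathbb E\lambda_J=\log d$ by (4). We also have
$$\mathbb P(J>j)=\frac{\binom{r-d}j}{\binom rj},\qquad\max(\lambda_J,0)=\log r-\sum_{j=1}^tc_j\mathbf 1_{\{J>j\}}.$$
Thus (7) holds with $\varepsilon(d)=\mathbb E\max(-\lambda_J,0)$. The possible values of $J$ are $1,\dots,r-d+1$. Since $\lambda_t>0>\lambda_{t+1}$, we have $\varepsilon(d)>0$ exactly when $r-d+1\ge t+1$. ∎

Expansions in binomial moments of this kind are a standard way to prove extremal properties of MDS codes; see Ashikhmin and Barg [3] and Cohn and Zhao [5]. Theorem 7 allows us to apply this one to arbitrary templates.

## 5. Proof of Theorem 1

Let $\mathcal T$ be a template. Let $m_j$ be the average of $\rho_{\bigcup_{i\in S}G_i}(\mu)$ over all $j$-element sets $S\subseteq[r]$. A pair $(x,y)$ is non-adjacent in exactly $\binom{r-d(x,y)}j$ of these unions. Averaging (7) therefore gives
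$$U-\operatorname{val}(\mathcal T)=\sum_{j=1}^tc_j(m_j-q^{-j})+\sum_{x,y}\mu(x)\mu(y)\,\varepsilon(d(x,y)).\tag{8}$$

Fix $\ell\le t$. By (6), the sequence obtained from $(c_j)$ by lowering $c_\ell$ to $v_\ell$ still satisfies the hypothesis of Theorem 7. Apply that theorem with this sequence to every ordered list of $t$ distinct colours, and average. With (8), this gives
$$U-\operatorname{val}(\mathcal T)\ge(c_\ell-v_\ell)(m_\ell-q^{-\ell}).\tag{9}$$
For $\ell=1$, the right side is nonnegative by (3) and (6). Theorem A now gives $Q(r,k)\le U$.

Since an optimal reduced template exists, the next proposition completes the proof.

**Proposition 10.** *A reduced template has value $U$ if and only if it is the code template of an $(r,t,q)$ MDS code with uniform weights. Every such code template is reduced.*

*Proof.* The template of an MDS code is reduced because $r-t+1\ge2$. With uniform weights it has $m_j=q^{-j}$ for $j\le t$, and all the terms $\varepsilon(d(x,y))$ vanish. So its value is $U$ by (8).

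Conversely, let $\mathcal T$ be reduced with value $U$. By (9) with $\ell=1$, equality holds in (3) for each $G_i$.

Fix $i$. Since $\mu$ is positive and minimises $\rho_{G_i}$ among probability weightings, the Lagrange condition gives $\mu(\bar\Gamma(x))=1/q$ for every $x$. The non-neighbourhoods of the vertices of a maximal clique cover $V$. There are at most $q$ of them, so they are disjoint. Every edge lies in a maximal clique, so adjacent vertices have no common non-neighbour. Thus non-adjacency is an equivalence relation, and $G_i$ is complete $q$-partite.

Label the parts of each $G_i$ by $[q]$. This maps $V$ into $[q]^r$, injectively because $\mathcal T$ is reduced. So $\mathcal T$ is a code template.

A union of $j$ of its graphs is $q^j$-partite, so $m_j\ge q^{-j}$. Every term in (8) must therefore vanish. By Lemma 9, distinct words of $V$ have distance at least $r-t+1$. Hence any $t$ coordinates determine a word of $V$. It follows that
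$$|V|\le q^t\qquad\text{and}\qquad\sum_x\mu(x)^2=m_t=q^{-t}.$$
By Cauchy–Schwarz, $|V|=q^t$ and $\mu$ is uniform. ∎

## 6. Proof of Theorem 2

By Theorem 1 and Proposition 10, we have $Q(r,k)=U$, and the optimal reduced templates are exactly the uniformly weighted MDS codes.

Let $V$ be such a code, and let $x\in[q]^r$ be any word. On any given $j\le t$ coordinates, a proportion $q^{-j}$ of the codewords agree with $x$. So (7) gives
$$\frac1N\sum_{y\in V}\log^+d_H(x,y)=U-\frac1N\sum_{y\in V}\varepsilon(d_H(x,y)).\tag{10}$$

**The strong extension property.** Add a vertex $w$ as in the definition of this property. Since the extended graph $G_i$ is $K_{q+1}$-free, $w$ has no neighbour in one of the $q$ parts of $G_i$. Let $x_i$ be the label of such a part. This defines a word $x$, and $wy$ can be an edge of $G_i$ only if $y_i\ne x_i$. In particular $d(w,y)\le d_H(x,y)$.

By assumption, the average of $\log^+d(w,y)$ over $y\in V$ is $U$. So (10) forces
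$$\varepsilon(d_H(x,y))=0\quad\text{and}\quad\log^+d(w,y)=\log^+d_H(x,y)\qquad\text{for all }y\in V.$$
The codeword that agrees with $x$ in the first $t$ coordinates is within distance $r-t$ of $x$. By Lemma 9 it equals $x$, so $x\in V$.

Every other codeword $y$ has $d_H(x,y)\ge2$, and hence $d(w,y)=d_H(x,y)$. Also $d(w,x)=0$. Thus $w$ and $x$ have the same neighbourhood in every $G_i$, and Theorem B applies.

**Counting colourings.** Let $\mathcal P$ be the set of optimal reduced templates on $[N]$. There are $N!\,M$ bijections from $[N]$ to an MDS code. Two of them give the same template exactly when they differ by a permutation of the symbols in each coordinate. Hence $|\mathcal P|=N!\,M/(q!)^r$.

For $\mathcal T\in\mathcal P$, let $L_{\mathcal T}$ be the matrix $(\log^+d(x,y))_{x,y}$. Its row sums are $NU$ by (10). For $S\subseteq[r]$, let $A_S$ be the $0/1$ matrix that records whether two codewords agree on $S$. By (7),
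$$L_{\mathcal T}=(\log r)\mathbf 1\mathbf 1^{\mathsf T}-\sum_{j=1}^t\frac{c_j}{\binom rj}\sum_{|S|=j}A_S.$$
Each $A_S$ is positive semidefinite, and $A_S$ is the identity when $|S|=t$. Therefore, whenever $\sum_xz_x=0$,
$$Z(z):=\sum_{\mathcal T\in\mathcal P}\exp\big(\tfrac12z^{\mathsf T}L_{\mathcal T}z\big)\le|\mathcal P|\,e^{-c_t\|z\|^2/2}.\tag{11}$$
For $0\le a<N$, let $C_a$ be the maximum of $Z(z)$ over all $z\in(\mathbb Z-a/N)^N$ with $\sum_xz_x=0$. By (11), the maximum is attained, and only finitely many such $z$ have $Z(z)\ge C_a/2$.

Let $n\equiv a\pmod N$, and consider the complete $N$-partite graph with part sizes $n_x=n/N+z_x$. The number of its colourings that follow $\mathcal T$ is
$$\prod_{x<y}d(x,y)^{n_xn_y}=\exp\big(\tfrac12Un^2+\tfrac12z^{\mathsf T}L_{\mathcal T}z\big).$$
For fixed $z$ and $n\to\infty$, almost all of these colourings use every permitted colour between every two parts. Colourings with this property are distinct for distinct $\mathcal T$. Choosing $z$ to maximise $Z$ gives
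$$F(n,r,k)\ge(C_a-o(1))\,e^{Un^2/2}.$$

Conversely, by Theorem B an extremal graph is complete $N$-partite, and its vector $z$ satisfies
$$F(n,r,k)\le(1+o(1))\,Z(z)\,e^{Un^2/2}.$$
This proves the asymptotic formula. It also shows that $Z(z)=C_a$ for large $n$, so $z$ is bounded. When $a=0$, (11) shows that $z=0$ is the unique maximiser and that $C_0=|\mathcal P|$. ∎

## 7. Proof of Theorem 4

### Part (a)

The uniformly weighted code template on all of $[q]^r$ has value $B$. So $B\le Q(r,k)$.

Take two independent uniform words and inspect their coordinates in random order. The first difference occurs in position $j$ with probability $(q-1)q^{-j}$. Given that the distance is $d\ge1$, this position is distributed as the variable $J$ in the proof of Lemma 9. Since $\mathbb E\lambda_J=\log d$, we obtain
$$B=(q-1)\sum_{j=1}^r\lambda_jq^{-j}.$$
For $j>t$ we have $-\lambda_j\le b_t+\dots+b_{j-1}$. Hence
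$$U-B\le\sum_{i=t}^{r-1}b_iq^{-i}.$$
Write $i=t+\ell\le r-1$. Then $(r-i)(\ell+2)\ge r-t+1\ge t$, so $b_i\le(\ell+3)/t$ by (5). Therefore
$$U-B\le\frac{q^{-t}}t\sum_{\ell\ge0}(\ell+3)2^{-\ell}=\frac{8q^{-t}}t.$$

### Part (b)

We may assume that $t\ge2$. By (5) and (6),
$$c_{t-1}-v_{t-1}=c_{t-1}-c_t/q\ge b_{t-1}/2\ge1/(2t).$$
By (9) and part (a), every optimal template satisfies
$$\frac1{|V|}\le\sum_x\mu(x)^2\le m_{t-1}\le q^{1-t}+16q^{-t}\le9q^{1-t}.$$
Now apply Theorem A.

### Part (c)

It suffices to show that every optimal reduced template is a code template. For $k\ge k_0(r)$, this follows from Corollary 3 and Proposition 10. So let $r\ge80$, and put
$$\beta=\frac1q+\frac1{3q^2}<\frac3{3q-1},\qquad\eta=\frac1{10rq^2}.$$

The Andrásfai–Erdős–Sós theorem [2] says that a $K_{q+1}$-free graph on $n$ vertices with minimum degree greater than $(1-\frac3{3q-1})n$ is $q$-partite. Applied to a large blow-up, it gives the following weighted form.

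> $(*)$ If $G$ is $K_{q+1}$-free and $\nu(\bar\Gamma(x))\le\beta|\nu|$ for every $x$ in the support of $\nu$, then this support induces a $q$-partite graph.

Fix an optimal reduced template and one of its graphs $G=G_i$. We show that $G$ is $q$-partite.

**Step 1: $G$ has nearly the Turán density.** Let $\delta=\rho_G(\mu)-1/q\ge0$. By (5) and (6), we have $c_1=b_1\ge1$ and $v_1\le c_2\le\frac23b_1$. So $c_1-v_1\ge1/3$. Also $m_1-1/q\ge\delta/r$ by (3), and $t\ge r/3$ by (2). Thus (9) and part (a) give
$$\delta\le72q^{-t}.$$
For $r\ge80$ we have $q^{t-5}\ge2^{0.429r-6}\ge28800r^2$. Hence
$$4q\delta\le\eta^2.\tag{12}$$

**Step 2: $G$ is nearly $q$-partite.** Choose $\nu$ with $0\le\nu\le\mu$ to minimise $\Psi(\nu)=\rho_G(\nu)-\beta|\nu|^2$. Decreasing a positive coordinate cannot decrease $\Psi$, so $\nu$ satisfies the hypothesis of $(*)$. Partition its support into independent sets $I_1,\dots,I_q$, and put $u=\sum_a\mu(I_a)$.

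By (3),
$$-\frac{|\nu|^2}{3q^2}\le\Psi(\nu)\le\Psi(\mu)=\delta-\frac1{3q^2}.$$
Thus $u^2\ge|\nu|^2\ge1-3q^2\delta$. In particular, $1-u\le\eta$ by (12).

Let $\kappa$ be the $\mu\times\mu$ measure of the ordered non-adjacent pairs whose ends lie in two different sets $I_a$. Then
$$\kappa+\sum_a\Big(\mu(I_a)-\frac uq\Big)^2\le\rho_G(\mu)-\frac{u^2}q\le\delta+3q\delta\le\eta^2.$$
So $\kappa\le\eta^2$, and $\mu(I_a)\le1/q+\eta$ for every $a$.

**Step 3: every vertex has large degree.** Fix $x\in V$. There is an index $a$ with $\mu(\Gamma(x)\cap I_a)\le\eta$. Otherwise, choose one vertex from each $\Gamma(x)\cap I_a$, independently and with probability proportional to $\mu$. The probability that some two are non-adjacent is at most $\kappa/(2\eta^2)\le1/2$. So some choice forms a $K_{q+1}$ with $x$, which is impossible.

Fix such an $a$. If $x$ lies in one of the independent sets, take $I_a$ to be that set. Let $W=\bigcup_{b\ne a}I_b$. Then $x\notin W$ and $G[W]$ is $K_q$-free. So replacing the neighbourhood of $x$ in $G$ by $W$ gives another template.

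For each $y\in\Gamma(x)\setminus W$, this change decreases $\log^+d(x,y)$ by at most $\log2<1$. These vertices have total weight at most $2\eta$. For each $y\in W\setminus\Gamma(x)$, it increases $\log^+d(x,y)$ by at least $\log\frac r{r-1}\ge1/r$, because the original template is reduced.

Optimality therefore gives $\mu(W\setminus\Gamma(x))\le2r\eta$. Consequently
$$\mu(\bar\Gamma(x))\le2r\eta+\mu(I_a)+(1-u)\le\frac1q+(2r+2)\eta<\beta.$$

By $(*)$, the graph $G$ is $q$-partite. Adding a missing edge between two of its parts would increase the value, so all such edges are present. This holds for every $G_i$. Labelling the parts maps $V$ into $[q]^r$, injectively because the template is reduced. So the template is a code template. ∎
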